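% Claude. Autonomous unpublished manuscript
\documentstyle{amsppt}
\magnification=\magstep1
\TagsOnRight
\define\R{{\bold R}}
\define\Z{{\bold Z}}
\define\CC{{\Cal C}}

\topmatter
\title Commuting vector fields and the semi-characteristic \endtitle
\abstract
Milnor's rank of a manifold is the maximal number of commuting, everywhere
independent vector fields on it. We decide when the rank is at least two for
every closed oriented manifold $M$ of dimension $n\ge 50$ which bounds a
manifold $W$ with $(W,M)$ 5-connected. The only obstructions are the Euler
characteristic and, for $n\equiv 1\pmod 4$, the Kervaire semi-characteristic.
Thus on such a manifold two independent vector fields can be chosen to commute
as soon as they exist. For odd $n$, this happens exactly when all the real
Poincar\'e-Reidemeister scalar products of Farber and Turaev are positive
definite. The result applies to Stein fillable manifolds, to sphere bundles
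with fibre of dimension at least five, and to 4-connected string boundaries.
\endabstract
\endtopmatter

\document

\heading{\bf \S 1. Introduction}\endheading

Let $M$ be a closed connected oriented smooth manifold of dimension $n$. The
{\it span\/} of $M$ is the largest number of vector fields on $M$ which are
linearly independent at every point. If the fields are also required to
commute, one obtains the {\it rank\/} of $M$. This is the largest $k$ such that
$\R^k$ acts locally freely on $M$. The problem of computing the rank was posed
by Milnor in 1963. By Hopf's theorem, the rank is positive if and only if
$\chi(M)=0$. The first substantial case is therefore that of two fields.

The existence of two independent fields is a question of homotopy theory. It
was settled by Thomas, Atiyah and Dupont, see \cite{Tho}, \cite{At}, \cite{AD}.
For $n\equiv 1\pmod 4$ the obstructions are the Stiefel-Whitney class
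$w_{n-1}(M)$ and the parity of the semi-characteristic
$$s\chi(M)=\sum_i \dim H_{2i}(M;\R).$$

The same two invariants occur in the theory of torsion. Turaev \cite{Tu}
attached a torsion to every Euler structure, that is, to a non-singular vector
field considered up to homology. Farber and Turaev \cite{FT} used these
torsions to compute the Poincar\'e-Reidemeister scalar product, and found that
its sign is governed by $w_{n-1}(M)$ and $s\chi(M)$. Hence this sign measures
whether a first vector field can be joined by a second one. The analytic
questions raised in \cite{FT} were taken up in \cite{BK}, \cite{BH} and
\cite{SZ}. Our starting point is a geometric question: does the same sign
decide whether the second field can commute with the first?

In dimension three it does not. Lima \cite{Li} proved that the parallelizable
manifold $S^3$ has rank one, and Rosenberg, Roussarie and Weil \cite{RRW} proved
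that the 3-manifolds of rank at least two are the torus bundles. Actions of
codimension one are similarly restricted in all dimensions, see \cite{Sa},
\cite{CR}. On the other hand, Thurston \cite{Th} showed that for $n\ge4$ every
field of 2-planes is homotopic to a foliation. His method of filling holes does
not carry over to actions, which have no plugs: a locally free action of $\R^2$
on $\R^n$ which is standard outside a ball is conjugate to the standard one.

In this paper we answer the question for a large class of manifolds. Suppose
that $n\ge 50$ and $M=\partial W$, where $W$ is compact and the pair $(W,M)$ is
5-connected. Our main result (Theorem 6.1) states that {\it $M$ has rank at
least two if and only if it has span at least two}. Explicitly, the condition
is that $\chi(M)=0$ and, when $n\equiv 1\pmod 4$, that $s\chi(M)$ is even. The
connectivity required of $(W,M)$ does not grow with $n$. No symmetry of $M$ is
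assumed, $M$ need not be stably parallelizable, and its fundamental group may
be any finitely presented group.

As applications, we settle the case of two fields for all Stein fillable
manifolds and all sphere bundles of vector bundles of rank at least six, in
dimensions $n\ge 50$. For example, the unit tangent bundle of every closed
manifold of dimension at least 26 carries a locally free action of $\R^2$.

The result falls short of a full solution of Milnor's problem. It concerns two
fields only. It says nothing about manifolds which do not bound in the above
sense, in particular about aspherical manifolds. We made no attempt to lower
the number 50.

The proof takes place in the filling $W$. We embed a cubical model of $W$ into
its own square, in the manner of the Alexander-Whitney approximation to the
diagonal. A single flow, built one cube at a time, then gives two commuting
flows, one for each factor. They are independent outside a part of $W$ of
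cohomological dimension five. The boundary of this part is a manifold of rank
at least two, and it can be turned into $M$ by surgeries of dimension at most
five. We show that the action survives these surgeries provided that their
alternating number is zero. This number is $\chi(W)$ up to sign, which is how
the semi-characteristic enters.

Three ideas are borrowed. The pairing of surgeries into round surgeries is due
to Asimov \cite{As}. The passage from one local circle action to another
through a region where they commute comes from the $T$-structures of Cheeger
and Gromov \cite{CG}. The surgery argument of Section 8.1 is the standard one
of Wall \cite{Wa} and Kreck \cite{Kr}.

The paper is organized as follows. Section 2 treats the open sets on which one
of the two fields is periodic. In Section 3 we prove a surgery theorem for
commuting fields. Section 4 constructs the flow on a cube complex, and Section
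5 introduces cubical coordinates on $W$. In Section 6 we state the main theorem
and define an auxiliary manifold $D$ with two commuting fields. Two properties
of $D$ are established in Section 7. They are combined in Section 8 to prove
the main theorem. Section 9 contains the applications and some questions.

\heading{\bf \S 2. Commuting pairs and their zones}\endheading

Where one field of a commuting pair generates a free circle action, the other
one can be changed almost at will. In this section we make this precise, and we
show how to merge two such regions.

\subheading{2.1. Conventions} Manifolds and vector fields are of class
$C^\infty$. Throughout, $n\ge 50$ and $S^1=\R/\Z$. A map is {\it
$k$-connected\/} if it is bijective on $\pi_0$ and, on each component, bijective
on $\pi_i$ for $i<k$ and surjective on $\pi_k$. A pair of spaces has {\it
homotopy dimension\/} at most $d$ if, up to homotopy equivalence, the larger
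space is obtained from the smaller one by attaching cells of dimension at most
$d$.

We shall often use the following form of the Poincar\'e-Hopf theorem. On a
compact connected manifold, a non-singular field given near the boundary and
tangent to it extends without zeros if and only if the Euler characteristic of
the manifold vanishes.

\subheading{2.2. Zones} A {\it commuting pair\/} on a closed $n$-manifold $N$
is a pair $(X,Y)$ of everywhere independent vector fields with $[X,Y]=0$. A
{\it zone for\/} $X$ is an open set, invariant under both flows, on which the
flow of $X$ is a free action of $S^1$. Any open set on which $X$ generates a
free action of $S^1$ lies in a zone. Indeed, the flow of $Y$ permutes such
sets, so their union is a zone. Zones for $Y$ are defined in the same way.

We call the pair {\it rich\/} if some zone contains an open set $O$ whose
inclusion into $N$ is 7-connected. We call $N$ rich if it carries a rich pair.
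Here $N$ may be disconnected. For example, a principal circle bundle over a
closed connected manifold with zero Euler characteristic is rich: take for $X$
the generator of the action, and for $Y$ an invariant lift of a non-singular
field on the base.

\proclaim{2.3. Lemma} Let $P$ be a zone for $X$. Let
$\Sigma_0\subset\Sigma\subset P$ be compact $X$-invariant sets whose images in
$P/S^1$ form a polyhedral pair of homotopy dimension at most $n-3$. Let $Y'$ be
an $X$-invariant field near $\Sigma$ which is independent of $X$ and equals $Y$
near $\Sigma_0$. Then there is a commuting pair $(X,Y_1)$ such that $Y_1=Y'$
near $\Sigma$, and $Y_1=Y$ outside any prescribed invariant neighbourhood of
the closure of $\Sigma\setminus\Sigma_0$.
\endproclaim

\demo{Proof} The invariant fields independent of $X$ are the sections of a
bundle over $P/S^1$ with fibre $\R^n\setminus\R\simeq S^{n-2}$. By obstruction
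theory, $Y$ and $Y'$ are homotopic as such sections near $\Sigma$, relative to a
neighbourhood of $\Sigma_0$. Cut this homotopy off by an invariant function.
\qed\enddemo

\proclaim{2.4. Lemma} Let $(X,Y)$ be a commuting pair on $N$, let $P$ be a zone
for $X$, and let $Q$ be a zone for $Y$. Assume that the resulting action of
$T^2$ on $P\cap Q$ is free. Assume also that there is a 7-connected map from a
finite complex to $N$ with image in $P\cup Q$. Then $N$ is rich.
\endproclaim

\demo{Proof} {\it Step 1: a third circle action.} We may assume that the complex
has dimension at most 7. Replace it by the boundary $L$ of its regular
neighbourhood in $\R^{16}$. This gives a closed 15-manifold and a 7-connected
map $g:L\to N$ with image in $P\cup Q$. By general position, we may assume that
$g$ is an immersion, that $X$ and $Y$ are independent modulo $dg(TL)$, and that
the maps
$$g^{-1}(P)\to P/S^1,\qquad g^{-1}(Q)\to Q/S^1,\qquad
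g^{-1}(P\cap Q)\to (P\cap Q)/T^2$$
are injective. We identify $L$ with its image. Choose a function $\tau$ on $L$
with no critical values in $[-4,4]$ such that $\{\tau\ge-4\}\subset P$ and
$\{\tau\le4\}\subset Q$.

The bundle $\nu=TN|_L/(TL+\R X+\R Y)$ has rank $n-17$, so it splits as
$\nu'\oplus\R^2$. Over $\{|\tau|\le4\}$ it is the normal bundle of $L$ in
$(P\cap Q)/T^2$. A tubular neighbourhood there lifts to an equivariant embedding
into $N$ of the product of $T^2$ with a disc bundle of $\nu$. Let $\Omega_0$ be
the part of its image lying over $\{|\tau|<3\}$.

Over $\{\tau\ge2\}$, the normal bundle of $L$ in $P/S^1$ is $\nu\oplus\R Y$.
Choose a tubular neighbourhood which, over $\{2\le\tau\le4\}$, is given by the
previous one and by short arcs of the orbits of $Y$. Its lift gives an
$X$-invariant open set $\Omega_+$ over $\{\tau>2\}$. In the same way we get a
$Y$-invariant open set $\Omega_-$ over $\{\tau<-2\}$.

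If the discs are small, the injectivity of the three maps shows that these sets
meet only over their common values of $\tau$, where their coordinates agree.
Thus $\tau$ extends to $\Omega=\Omega_-\cup\Omega_0\cup\Omega_+$, and the
rotation of the summand $\R^2$ defines a circle action on $\Omega$. Its
generator $Z$ commutes with $X$ on $\Omega_0\cup\Omega_+$ and with $Y$ on
$\Omega_0\cup\Omega_-$. These fields preserve $\tau$ on the same sets.

Push $L$ along a small constant vector in $\R^2$ to obtain a copy $L'$. Let
$\Sigma$ be the union of the orbits through $L'$ of the following tori: the one
generated by $X,Y,Z$ over $\{|\tau|\le2\}$, by $X,Z$ over $\{\tau\ge2\}$, and by
$Y,Z$ over $\{\tau\le-2\}$. This is a compact polyhedron of dimension at most
18, and the three torus actions are free near the respective parts of $\Sigma$.

{\it Step 2: a normal form near $\Sigma$.} Choose a smooth function $\alpha$
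with $\alpha(\tau)=0$ for $\tau\le1/2$ and $\alpha(\tau)=\pi/2$ for $\tau\ge1$.
By Lemma 2.3 we can replace $Y$, near $\Sigma\cap\{\tau\ge0\}$, by
$\cos\alpha(\tau)\,Y+\sin\alpha(\tau)\,Z$. The change is supported near
$\Sigma\cap\{\tau\ge1/4\}$. Therefore $\Sigma\cap\{\tau\le0\}$ still lies in a
zone for the second field, and we can change the first field there in the same
way. We obtain a commuting pair on $N$ which near $\Sigma$ equals
$$\Phi_0(\tau)=\bigl(\cos\alpha(-\tau)\,X+\sin\alpha(-\tau)\,Z,\ \
\cos\alpha(\tau)\,Y+\sin\alpha(\tau)\,Z\bigr).\tag2-1$$
Here and below $X,Y$ denote the original fields.

{\it Step 3: rotating the frame.} Regard (2-1) as a path of 2-frames in the
vector space with basis $X,Y,Z$. It equals $(Z,Y)$ for $\tau\le-1$ and $(X,Z)$
for $\tau\ge1$. We claim that there is a smooth homotopy $\Phi_r(\tau)$,
$0\le r\le1$, of such paths with the following properties:

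(i) $\Phi_r(\tau)=(X,Z)$ for $\tau\ge1$;

(ii) for $\tau\le-1$, the frame $\Phi_r(\tau)$ is independent of $\tau$ and lies
in the span of $Y,Z$;

(iii) the second vector of $\Phi_1(\tau)$ is $Z$ for all $\tau$.

\noindent Indeed, for $\tau\le-1$ rotate $(Z,Y)$ to $(-Y,Z)$ in its own plane.
For $\Phi_1$ take a path from $(-Y,Z)$ to $(X,Z)$ with constant second vector.
The obstruction to filling the resulting square lies in $\pi_1(SO(3))=\Z/2\Z$.
It changes if we add a full turn to the rotation, so we can make it vanish.

Choose a function $\beta$ with values in $[0,1]$, supported where (2-1) holds
and equal to 1 near $\Sigma\cap\{\tau\le1\}$. We require that it be invariant
under $X,Y,Z$ for $|\tau|<3/2$, and under $Y,Z$ for $\tau<0$. It is obtained by
averaging a cut-off function over the two tori and patching by functions of
$\tau$.

Now replace $\Phi_0(\tau)$ by $\Phi_\beta(\tau)$. At every point the new fields
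are combinations of commuting fields which annihilate all the coefficients.
Hence they form a commuting pair. By (i) and (iii), the second field equals $Z$
near $\Sigma$. So a tubular neighbourhood of $L'$ lies in a zone for it. The
inclusion of this neighbourhood into $N$ is 7-connected. \qed\enddemo

\heading{\bf \S 3. Surgery on rich manifolds}\endheading

The aim of this section is Theorem 3.3. It says that richness survives any
sequence of low-dimensional surgeries whose alternating number is zero.

\subheading{3.1. Double surgeries} Write $\Pi_b=S^b\times S^{n-b}$. Surgery on
a {\it trivial\/} $a$-sphere, that is, a standardly framed sphere in a ball,
adds a connected summand $\Pi_{a+1}$. Surgery on the {\it core\/} $S^b\times pt$
of a summand $\Pi_b$ removes this summand.

A {\it double surgery of type\/} $a$ is a pair of surgeries on disjoint framed
spheres of dimensions $a$ and $a+1$. We require that the two spheres lie in one
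component, except possibly for one point of a 0-sphere. For $a=0$ we also
require that the 1-sphere be trivial.

By Asimov's fundamental lemma \cite{As}, a double surgery has the same result
as a {\it round surgery\/} along a framed submanifold $T\cong S^1\times S^a$.
This operation replaces
$$S^1\times S^a\times D^{c}\quad\text{by}\quad S^1\times D^{a+1}\times S^{c-1},
\qquad c=n-a-1.$$
The submanifold $T$ is the ambient connected sum of the $(a+1)$-sphere with the
boundary of a small normal 2-disc bundle of the $a$-sphere. In particular, the
circles $S^1\times pt\subset T$ are null-homotopic in the ambient manifold. The
result is unchanged if the framing of $T$ is twisted by a loop $S^1\to SO(c)$,
because this twist extends over $S^1\times D^{a+1}\times S^{c-1}$.

\proclaim{3.2. Lemma} Let $N$ be rich. Let $N'$ be obtained from $N$ by two
disjoint double surgeries of types $a_1,a_2\le6$, with $a_1+a_2$ odd. Assume
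that the two spheres of dimensions $a_1+1$ and $a_2+1$ lie in the same component
of $N$. Then $N'$ is rich.
\endproclaim

\demo{Proof} Let $P$ be a zone for $X$, and let $O\subset P$ be an open set with
7-connected inclusion into $N$. Put $B=P/S^1$. Let $T_1,T_2$ be the framed
submanifolds of Section 3.1. They have dimension at most 7, so we can isotope
them into $O$. Join a circle $S^1\times pt$ of $T_1$ to one of $T_2$ by an
annulus in $O$. This is possible since both circles are null-homotopic.

By general position, the union of $T_1$, $T_2$ and the annulus projects to an
embedded copy of itself in $B$. Then $P\to B$ has a section, containing this
union, over a neighbourhood of the copy. The normal bundles of the $T_i$ have
high rank, so we may assume that the first vector of each framing is $X$. The
other vectors frame the image of $T_i$ in $B$.

The rotation of the factor $S^1$ of $T_i$, extended by this framing, is a free
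circle action on a tubular neighbourhood of the image. We can extend these two
actions along a tube around the annulus if the two framings of its boundary
circles agree in $\pi_1(SO)$. We arrange this by twisting the framing of $T_2$.
We obtain a compact codimension zero submanifold $\widehat U\subset B$, of
homotopy dimension at most 7, with a free circle action.

Using the section, write the preimage of $\widehat U$ as $U=S^1\times\widehat U$
and lift the action to it. By Lemma 2.3, we may assume that its generator is
$Y$. Thus $X,Y$ generate a free action of $T^2$ on $U$. Moreover, $Y$ rotates
the first factor of each surgery region $S^1\times S^{a_i}\times D^{c_i}$.

The circle action of $Y$ therefore extends freely to the manifold $U'$ obtained
from $U$ by the two round surgeries. Its quotient $U'/Y$ is connected. It is
obtained from $U/Y$, which has zero Euler characteristic, by surgeries of
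dimensions $a_1$ and $a_2$. Hence
$$\chi(U'/Y)=\bigl((-1)^{a_1}+(-1)^{a_2}\bigr)\bigl((-1)^n-1\bigr)=0.\tag3-1$$
Near the boundary of $U'/Y$, the field $X$ induces a non-singular field tangent
to the boundary. By (3-1) it extends without zeros. Lift the extension to a
$Y$-invariant field on $U'$ which equals $X$ near $\partial U'$. This gives a
commuting pair on $N'$.

Let $U_0\subset\operatorname{Int}U$ be a compact $T^2$-invariant set outside of
which neither the manifold nor $X$ has been changed. For the new pair,
$P\setminus U_0$ is a zone for the first field and $\operatorname{Int}U'$ is a
zone for the second. The torus acts freely on their intersection. Their union
contains the manifold $O'$ obtained from $O$ by the two surgeries.

The $T_i$ have codimension greater than 8. So the inclusion $O\to N$ stays
7-connected when they are removed, and hence $O'\to N'$ is 7-connected. Now apply
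Lemma 2.4. \qed\enddemo

\proclaim{3.3. Theorem} Let $N$ be a rich manifold with a distinguished
component. Let $N'$ be obtained from $N$ by successive surgeries of dimensions
$a_1,\dots,a_m\le5$. Assume that each sphere lies in the current distinguished
component, except possibly for one point of a 0-sphere. If
$\sum_i(-1)^{a_i}=0$, then $N'$ is rich.
\endproclaim

\demo{Proof} All connected summands below are placed in the distinguished
component. First perform double surgeries of types 4 and 5 on trivial spheres.
By Lemma 3.2, the result
$$N\,\#\,\Pi_5\,\#\,\Pi_6\,\#\,\Pi_6\,\#\,\Pi_7\tag3-2$$
is rich. We keep these four summands in reserve.

A trivial 5-sphere and the core of a reserve $\Pi_6$ define a double surgery of
type 5 which does not change the manifold. A trivial 6-sphere and the core of
the reserve $\Pi_7$ define one of type 6. Any double surgery of type at most 6,
performed away from the reserve, can be combined with the one of these two which
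has the opposite parity. By Lemma 3.2, it then preserves richness.

Perform the given surgeries in turn, pairing the $i$-th one with a trivial
$(a_i+1)$-sphere. We obtain the connected sum of $N'$, the reserve, and the
manifolds $\Pi_{a_i+2}$. For $b\le5$, a summand $\Pi_b$ can be exchanged for
$\Pi_{b+2}$ by the double surgery on its core and a trivial $(b+1)$-sphere. In
this way we turn each $\Pi_{a_i+2}$ into $\Pi_6$ or $\Pi_7$, according to the
parity of $a_i$. By hypothesis the two kinds are equal in number. We remove them
in pairs by double surgeries of type 6.

Finally, remove the four summands (3-2) at once, by double surgeries of types 5
and 6. Lemma 3.2 applies to this last step too. \qed\enddemo

\heading{\bf \S 4. A non-singular flow on a cube complex}\endheading

A flow which preserves all the cubes of a cube complex has a fixed point in
every cube. We show in this section that one can get rid of the fixed points by
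deleting a subset of homotopy dimension two.

\subheading{4.1. Collared objects} Let $I$ be a finite set, and let $\CC$ be a
subcomplex of the cube $[0,1]^I$, with coordinates $x_v$. Consider a function, a
subset or a vector field on $\CC$, smooth on each closed cube. We call it {\it
collared\/} if, near each facet $x_v=0$ or $x_v=1$ of each cube, it is the
product of its restriction to the facet with the $x_v$-interval. For a vector
field this includes the vanishing of the $x_v$-component there. In particular, a
collared field is tangent to all cubes.

Collared objects are built by induction on the dimension of a cube $c$. An
object given on $\partial c$ has a unique collared extension to a thin
neighbourhood of $\partial c$. Rounding the corners inside this neighbourhood,
we obtain a smooth ball $B\subset c$ near whose boundary $S$ all the data are
products. It remains to extend them over $B$.

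\proclaim{4.2. Proposition} There is a collared function $f$ on $\CC$, having 0
as a regular value on each cube, with the following properties. Put
$$K=\{f\le0\},\qquad F=\{f=0\},\qquad G=\{f\ge0\}.$$

(1) For each cube $c$, the pair $(K\cap c,K\cap\partial c)$ has homotopy
dimension at most 2.

(2) There is a collared vector field $V$ on $G$, without zeros, such that $Vf=0$
near $F$. It generates a free circle action on a collared open set $T\subset G$.

(3) There is a collared closed set $A\subset T$ which meets each cube in a
submanifold with corners. If $\dim c\ge20$, then the inclusions
$A\cap c\to G\cap c$ and $A\cap F\cap c\to F\cap c$ are 7-connected.

(4) Near $F$ the objects $V,T,A$ are products with respect to a collar of $F$,
which is itself collared and has normal coordinate $f$.
\endproclaim

\demo{Proof} We construct all the objects together, by induction on $j=\dim c$,
in the notation of Section 4.1. Each one is first defined on $F\cap B$ and then
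extended as a product over the collar of $F$. This will ensure (4).

{\it Cubes of dimension at most 3.} For $j\le1$ take $f<0$. For $j=2$, let
$G\cap c$ be an annulus in the interior of $c$, and let $V$ be its rotation. The
set $K\cap c$ consists of a collar of $\partial c$ and a disc, so (1) holds.

For $j=3$, the set $G\cap S$ consists of six annuli. Let $G\cap B$ be their
product with a short inward interval, with the inner corners rounded, and let
$V$ again be the rotation. The 3-manifold $K\cap B$ is connected, and its
boundary is not contained in $S$. It therefore has a handle decomposition on
$K\cap S$ without 3-handles, which gives (1).

{\it The function $f$ for $j\ge4$.} Begin with $K\cap B$ equal to a collar of
$K\cap S$. Then $G\cap B$ is connected. Attach 1-handles to $K\cap B$, inside
$B$, so as to make $F\cap B$ connected. Attaching a further trivial handle of
index $i=1$ or $2$ keeps $F\cap B$ and $G\cap B$ connected, and it changes
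$\chi(G\cap B)$ by $(-1)^{i+j+1}$. We can thus arrange that
$$\chi(G\cap B)=0.\tag4-1$$
Choose $f$ accordingly. Property (1) holds by construction.

We claim that
$$\chi(F\cap B)=0.\tag4-2$$
By induction, $G\cap S$ and its boundary $F\cap S$ carry the non-singular field
$V$, so both have zero Euler characteristic. If $j$ is even, then $F\cap B$ is
odd-dimensional with boundary $F\cap S$, and (4-2) follows. If $j$ is odd, then
$$0=2\chi(G\cap B)=\chi(\partial(G\cap B))=\chi(F\cap B).$$

{\it The sets $A$ and $T$.} We construct a collared compact submanifold
$\widehat A\subset G$ of codimension two, with a trivialized tubular
neighbourhood $\widehat A\times D^2$. It is empty in the cubes of dimension less
than 20. In the other cubes it is obtained from its part on the boundary by
attaching handles of index at most 7. In particular, its part in $S$ is always a
thickening of a complex of dimension at most 7.

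Let $j\ge20$. Begin with a collar of $\widehat A\cap F\cap S$ in $F\cap B$. Its
inclusion into $F\cap B$ can be made 7-connected by attaching finitely many
cells of dimension $i\le7$. Since $\dim(F\cap B)\ge19$, general position allows
us to embed each cell, with its boundary on the free boundary of the part already
built, and with its interior outside the tubular neighbourhood of that part. The
normal 2-frame of $\widehat A$ extends over the cell, because the group
$\pi_{i-1}$ of the Stiefel manifold of 2-frames in $\R^{j-1-i}$ vanishes. Its
orthogonal complement thickens the cell to a handle of $\widehat A$. Then repeat
the argument in $G\cap B$, beginning with a collar of the part of $\widehat A$ in
$\partial(G\cap B)$.

Let $T$ be the product of $\widehat A$, with its free boundary deleted, and the
open annulus $\{1/2<|w|<1\}\subset D^2$. Let $A$ be a slightly shrunken copy of
$\widehat A\times\{3/4\}$. Then (3) holds.

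{\it The field $V$ for $j\ge4$.} By (4-2), the field $V$ extends without zeros
over $F\cap B$. Relative to its part in $S$, the closure of $T$ has homotopy
dimension at most 8, and it is empty unless $j\ge20$. Hence we can homotope the
extension so that it is the rotation of $D^2$ on $T\cap F\cap B$. Now $V$ is
given on the whole boundary of $G\cap B$ and is tangent to it. By (4-1) it extends
without zeros over $G\cap B$. A second homotopy makes it the rotation on
$T\cap B$. \qed\enddemo

\heading{\bf \S 5. Cubical coordinates}\endheading

In this section $W$ is a compact $(n+1)$-manifold with boundary $M$. We map $W$,
with contractible fibres, onto a subcomplex of the square of a cube complex.

\subheading{5.1. The cube complex of a triangulation} Fix a smooth triangulation
of $W$, with vertex set $I$. Let $\CC\subset[0,1]^I$ be the set of points whose
support is a simplex and whose largest coordinate is 1. Its open cubes correspond
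to the pairs of simplices $\emptyset\ne\sigma\subset\tau$: the coordinates are
equal to 1 on $\sigma$, lie in $(0,1)$ on $\tau\setminus\sigma$, and vanish
elsewhere. This is the usual cubical subdivision, so $\CC$ is a PL manifold. Let
$\CC_M$ be the subcomplex corresponding to $M$.

\proclaim{5.2. Lemma} There are a collar $M\times[0,1]\subset W$ with coordinate
$\mu$, extended by 1 outside the collar, and continuous functions
$s_v:W\to[0,2]$, $v\in I$, with the following properties.

(1) The set $\{0<s_v<2\}$ is a two-sided collar of a hypersurface, with normal
coordinate $s_v$ and normal field $\xi_v=\partial/\partial s_v$. The fields
$\xi_v$ and $\partial/\partial\mu$ commute, and each of them preserves the
coordinates belonging to the others.

(2) The map $(s_v/2)_{v\in I}$ sends $W$ onto $\CC$ and $M$ onto $\CC_M$. The
fibres of these two maps are contractible compact manifolds with corners.
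\endproclaim

\demo{Proof} Let $u_v$ be the barycentric coordinates, and put $\delta=1/(2n+4)$.
The hypersurfaces $\{u_v=\delta\}$ divide $W$ into strata of the form
$$\{u_v>\delta\ \text{on}\ \sigma,\quad u_v=\delta\ \text{on}\
\tau\setminus\sigma,\quad u_v<\delta\ \text{elsewhere}\},\tag5-1$$
one for each pair of simplices $\emptyset\ne\sigma\subset\tau$. Transfer the
coordinates outside $\tau$ linearly to a fixed vertex of $\sigma$. This retracts
(5-1) onto a convex subset of $\tau$, so the stratum is contractible. The same
holds for the strata of $M$.

Next we smooth these hypersurfaces. Let $p\in W$, and let $J$ be the set of $v$
with $u_v(p)=\delta$. The smallest simplex containing $p$ has all the elements of
$J$ as vertices, and at least one other vertex. So there are vectors $e_v$,
$v\in J$, tangent to it at $p$, for which the matrix $(du_w(e_v))_{v,w\in J}$ is
the identity. Extend them as constant fields in a chart. If $p\in M$, use a chart
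adapted to $M$, so that the $e_v$ are tangent to $M$. The functions $u_w$ are
Lipschitz, and near $p$ this matrix is almost everywhere close to the identity.

Let $\widetilde u_v$ be sufficiently close smooth approximations to the $u_v$,
obtained by convolution in charts and a partition of unity. The property of the
matrix then persists for all the functions
$u_v^\lambda=(1-\lambda)u_v+\lambda\widetilde u_v$, $0\le\lambda\le1$. Therefore
the $u^\lambda_v$ with $v\in J$, together with complementary linear coordinates,
form a bi-Lipschitz chart near $p$ which depends continuously on $\lambda$.

It follows that the hypersurfaces $\{\widetilde u_v=\delta\}$ and $M$ are in
general position. It also follows that the family of stratifications is locally
trivial in $\lambda$, hence topologically trivial \cite{Si}. So the strata
defined by the $\widetilde u_v$ are contractible too.

Hypersurfaces in general position have compatible thin collars, constructed by
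induction starting from the deepest intersections. Rescale the normal coordinate
of the $v$-th collar to $[0,2]$. Extend it by 0 on the side where
$\widetilde u_v<\delta$ and by 2 on the other side. This gives (1). A fibre in
(2) is a stratum with thin open collars of its ends removed. \qed\enddemo

\subheading{5.3. Splitting the coordinates} Put
$$x_v=\min(s_v,1),\qquad y_v=\max(s_v-1,0).\tag5-2$$
Both $x=(x_v)$ and $y=(y_v)$ map $W$ to $\CC$. Together they map $W$ onto the
subcomplex
$$\widetilde\CC=\{(x,y)\in\CC\times\CC:\ x_v=1\ \text{whenever}\ y_v>0\}.$$
The map $(x,y)\mapsto(x+y)/2$ identifies $\widetilde\CC$ with a subdivision of
$\CC$. We write $\widetilde\CC_M$ for the subcomplex corresponding to $M$.

The two projections $\widetilde\CC\to\CC$ have contractible fibres. The fibre
over $x$ is the simplex spanned by the $v$ with $x_v=1$. The fibre over $y$ is a
cone whose apex is the characteristic function of the support of $y$. The same is
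true of the two projections $\widetilde\CC_M\to\CC_M$.

We shall use the following theorem of Lacher \cite{La}. {\it A proper surjection
between Euclidean neighbourhood retracts, whose fibres are contractible compact
polyhedra, is a homotopy equivalence.} It applies to the above maps, and to their
restrictions over all the subsets considered below.

\heading{\bf \S 6. Main theorem. The manifold $D$}\endheading

We now state the main theorem and check its easy implications. Then we define the
manifold from which $M$ will be obtained by surgery.

\proclaim{6.1. Main Theorem} Let $M$ be a closed connected oriented manifold of
dimension $n\ge50$. Assume that $M$ is the boundary of a compact manifold $W$ such
that the inclusion $M\to W$ is 5-connected. Then the following conditions are
equivalent:

(a) $M$ carries two commuting, everywhere independent vector fields;

(b) $M$ carries two everywhere independent vector fields;

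(c) $\chi(M)=0$ and, if $n\equiv1\pmod4$, the semi-characteristic $s\chi(M)$ is
even.
\endproclaim

Clearly (a) implies (b). That (b) implies (c) is due to Hopf and Atiyah
\cite{At}. The remaining implication is proved in Section 8.

Note that $W$ is connected and orientable. For $n\equiv1\pmod4$ we have
$$\chi(W)\equiv s\chi(M)\pmod2.\tag6-1$$
Indeed, the exact sequence of $(W,M)$ and duality show that $\chi(W)-s\chi(M)$ has
the parity of the rank of the real intersection form of $W$, cf. \cite{LMP}. This
form is skew-symmetric, so its rank is even.

\subheading{6.2. Two commuting fields on a part of $W$} Apply Proposition 4.2 to
the complex $\CC$ of Section 5.1. Since $f$ is collared, $f(x)$ and $f(y)$ are
smooth functions on $W$. Denote by $V_v$ the components of $V$. On the set where
$f(x)\ge0$ and $f(y)\ge0$, define
$$X=\sum_{v\in I}V_v(x)\,\xi_v,\qquad Y=\sum_{v\in I}V_v(y)\,\xi_v.\tag6-2$$
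These fields are smooth because $V$ is collared.

Near any point, $X$ involves only those $\xi_v$ for which $0<s_v<1$ at this point,
and its coefficients depend only on the same $s_v$. Similarly, $Y$ involves only
the coordinates with $1<s_v<2$. Hence {\it $X$ and $Y$ commute and are everywhere
independent}. The field $X$ preserves $y$ and $\mu$, and $Y$ preserves $x$ and
$\mu$.

\subheading{6.3. The manifolds $R$, $C$ and $D$} Choose $\varepsilon\in(0,1)$ so
small that $\{0\le f\le\varepsilon\}$ lies in the collar of Proposition 4.2(4),
and $Vf=0$ there. Take a smooth function $\theta:\R\to[0,\infty)$ with
$\theta(0)=2$, with $\theta'(r)<0$ for $r<\varepsilon$, and with $\theta(r)=0$ for
$r\ge\varepsilon$. Put
$$h=\theta(f(x))+\theta(f(y))+\theta(\mu),$$
$$R=\{h\le1\},\qquad D=\{h=1\},\qquad C=\{h\ge1\}.\tag6-3$$

At any point, those of the functions $f(x),f(y),\mu$ whose values lie in
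$[0,\varepsilon]$ have independent differentials, since they depend on disjoint
sets of coordinates. So 1 is a regular value of $h$. The manifold $R$ lies in the
interior of $W$ and has boundary $D$. The manifold $C$ is a cobordism between $M$
and $D$.

The fields (6-2) are defined on $R$ and preserve $h$. Thus {\it they restrict to a
commuting pair on $D$}. Moreover $\chi(R)=\chi(D)=0$, and therefore
$$\chi(C)=\chi(W).\tag6-4$$

\heading{\bf \S 7. Two properties of $D$}\endheading

We prove here that the cobordism $C$ is cohomologically small and that $D$ is rich.
Neither statement uses the connectivity of $M\to W$.

\proclaim{7.1. Theorem} We have $H^i(C,M;\Cal A)=0$ for all $i>5$ and all local
systems $\Cal A$ on $C$.
\endproclaim

\demo{Proof} Put $K_1=\{x\in K\}$ and $K_2=\{y\in K\}$. Moving along the collars of
the three hypersurfaces $f(x)=0$, $f(y)=0$ and $M$, we can deformation retract $C$
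onto $M\cup K_1\cup K_2$. So it suffices to consider the pair
$(K_1\cup K_2,\,(K_1\cup K_2)\cap M)$.

By Section 5.3, each of the pairs $(K_1,K_1\cap M)$ and $(K_2,K_2\cap M)$ is
homotopy equivalent to $(K,K\cap\CC_M)$. By Proposition 4.2(1), this pair has
homotopy dimension at most 2.

Similarly, $(K_1\cap K_2,\,K_1\cap K_2\cap M)$ is homotopy equivalent to
$$\bigl((K\times K)\cap\widetilde\CC,\ (K\times K)\cap\widetilde\CC_M\bigr).
\tag7-1$$
The cubes of $\widetilde\CC$ are products $c'\times c''$ of cubes of $\CC$. Add them
to $\widetilde\CC_M$ in the order of increasing dimension. Each step attaches the
product of pairs
$$(K\cap c',K\cap\partial c')\times(K\cap c'',K\cap\partial c'').$$
Hence (7-1) has homotopy dimension at most 4. The claim now follows from the
Mayer-Vietoris sequence. \qed\enddemo

\proclaim{7.2. Theorem} The manifold $D$ is rich. \endproclaim

\demo{Proof} Put $P=D\cap\{x\in T\}$ and $Q=D\cap\{y\in T\}$. The part of $W$ where
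$x$ lies in a given open cube is the product of this cube with a fibre, and $X$ is
the field $V$ on the first factor. So $P$ is a zone for $X$. Likewise $Q$ is a zone
for $Y$. The torus acts freely on $P\cap Q$, because its two circles act freely on
$x$ and on $y$ respectively. By Lemma 2.4, it remains to find a 7-connected map to
$D$ with image in $P\cup Q$.

Attach to $\widetilde\CC$ an external collar $\widetilde\CC_M\times[0,1]$ along
$\widetilde\CC_M\times\{1\}$. The result $\widehat W$ is a PL manifold of dimension
$n+1$, divided into cubes. The functions $x,y,\mu$ define a map
$q:W\to\widehat W$ with contractible fibres. The function $h$ descends to
$\widehat W$, and $D=q^{-1}(D_0)$, where $D_0=\{h=1\}\subset\widehat W$. Set
$$A_0=\{p\in D_0:\ x(p)\in A\ \text{or}\ y(p)\in A\}.$$
By Lacher's theorem, the maps $D\to D_0$ and $P\cup Q\to q(P\cup Q)$ are homotopy
equivalences. Since $A_0\subset q(P\cup Q)$, it is enough to show that the inclusion
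$A_0\to D_0$ is 7-connected.

{\it One cube.} Let $e$ be a cube of $\widehat W$ of codimension at most 7. We claim
that $A_0\cap e\to D_0\cap e$ is 7-connected. Apart from the cubes in
$\partial\widehat W$, which miss $D_0$, we have $e=c'\times c''$ or
$e=c'\times c''\times[0,1]$, with $\dim c'+\dim c''\ge n-7$. One of $c',c''$ has
dimension at least 20. By symmetry we may assume that it is $c'$.

Write the points of $e$ as $(x,z)$, with $x\in c'$, and write
$h=\theta(f(x))+k(z)$. Put $E=\{k\le1\}$ and $E_1=\{k=1\}$. Over a point of
$E\setminus E_1$, the slice of $D_0\cap e$ is a level set of $f$ parallel to
$F\cap c'$. Over a point of $E_1$, it is $\{f\ge\varepsilon\}\cong G\cap c'$. Thus
$D_0\cap e$ is the homotopy pushout of
$$(F\cap c')\times E\ \longleftarrow\ (F\cap c')\times E_1\ \longrightarrow\
(G\cap c')\times E_1.\tag7-2$$

Let $A_1$ and $A_2$ be the subsets of $D_0\cap e$ where $x\in A$ and $y\in A$
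respectively. By Proposition 4.2(4), the set $A_1$ is the homotopy pushout of (7-2)
with $F,G$ replaced by $A\cap F$ and $A$. By Proposition 4.2(3), the inclusion
$A_1\to D_0\cap e$ is 7-connected.

Now replace $E$ and $E_1$ by their parts where $y\in A$. The same argument shows that
$A_1\cap A_2\to A_2$ is 7-connected, and hence so is $A_1\to A_1\cup A_2$. It follows
that $A_0\cap e=A_1\cup A_2\to D_0\cap e$ is 7-connected, as claimed.

{\it Gluing.} Divide $\widehat W$ into blocks, one for each cube $e$. The block of an
interior cube of codimension $i$ is the product of a slightly shrunken copy of $e$
with a small normal disc $D^i$. Since $f$ and $A$ are collared, $D_0$ and $A_0$ meet
this block in products with $D^i$.

Build $D_0$ from $A_0$ by adding the blocks in the order of increasing codimension.
Each step attaches the product of pairs
$$(D_0\cap e,\,A_0\cap e)\times(D^i,S^{i-1}).$$
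Up to homotopy, this adds only cells of dimension at least 8. For $i\le7$ this follows
from the claim, and for $i\ge8$ it is automatic. Therefore $A_0\to D_0$ is
7-connected. \qed\enddemo

\heading{\bf \S 8. Proof of Theorem 6.1}\endheading

We need two more lemmas. The first one leads from $D$ back to $M$. The second one is
used only for $n\equiv3\pmod4$, where it corrects a parity.

\proclaim{8.1. Lemma} Let $C$ be a compact $(n+1)$-manifold with boundary
$M\sqcup D$, where $M$ is connected. Assume that $H^i(C,M;\Cal A)=0$ for all $i>5$ and
all local systems $\Cal A$. Assume also that there is a retraction $\rho:C\to M$ such
that $TC$ is stably isomorphic to $\rho^*TM$. Then $M$ is obtained from $D$ by
surgeries of dimensions $a_1,\dots,a_m\le5$ with
$$\sum_i(-1)^{a_i}=\chi(C)-\chi(M).\tag8-1$$
The 0-dimensional surgeries come first, and they join one component of $D$ to each of
the others.
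\endproclaim

\demo{Proof} We attach handles to $C$ along $D$, keeping the notation $C,D$ for the new
manifolds. Each handle is attached along a sphere whose image under $\rho$ is
null-homotopic. Its framing is chosen so that $\rho$ and the stable isomorphism extend.
Handles of index at most 5 preserve the cohomological hypothesis.

By Poincar\'e-Lefschetz duality, $H_i(C,D;\Cal A)=0$ for $i<n-4$. In particular,
$D\to C$ is bijective on $\pi_0$ and surjective on $\pi_1$ of each component. Attach
1-handles joining the component of $C$ which contains $M$ to the others. Then
$\pi_1(D)\to\pi=\pi_1(M)$ is onto, and its kernel is normally generated by finitely
many elements. Kill them by 2-handles. Now $D$, $C$ and $M$ all have fundamental group
$\pi$, and $D\to C$ is $(n-5)$-connected by the Hurewicz theorem.

Take homology with coefficients in $\Z[\pi]$. Suppose that $H_i(C,M)=0$ for $i<j$,
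where $2\le j\le5$. Since $\rho$ is a retraction,
$$H_j(C,M)\cong\pi_j(C,M)\cong\ker\bigl(\rho_*:\pi_j(C)\to\pi_j(M)\bigr).$$
This module is finitely generated. Its elements are represented by disjoint embedded
spheres in $D$ with trivial normal bundles. For $j=2,3,4$ in turn, kill it by handles of
index $j+1$.

Now $H_i(C,M)=0$ for $i<5$, and the cohomology vanishes above degree 5 for all
coefficients. Hence $H_5(C,M)$ is the only non-zero homology module, and it is stably
free, see \cite{Wa}, Lemma 2.3. After attaching trivial 5-handles, it is free and has a
basis for which the Whitehead torsion of $(C,M)$ vanishes. Attach 6-handles along this
basis. The result is an $s$-cobordism, so its two ends are diffeomorphic.

The Euler characteristic of the final cobordism is $\chi(M)$. A surgery of dimension $a$
contributes $(-1)^{a+1}$ to it. This gives (8-1). \qed\enddemo

\proclaim{8.2. Lemma} Let $n\equiv3\pmod4$. There is a compact parallelizable
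$(n+1)$-manifold $H$ of homotopy dimension at most 2 such that $\chi(H)=1$ and
$\partial H$ is rich.
\endproclaim

\demo{Proof} Write $n=2m+1$, where $m$ is odd, and consider the Hopf action on
$S^n=\partial D^{n+1}$. Attach $(m+1)/2$ round handles
$S^1\times[0,1]\times D^{n-1}$ to $D^{n+1}$, equivariantly and orientably, each along
tubular neighbourhoods of two Hopf circles. Call the result $H$. It has homotopy
dimension at most 2, and $\chi(H)=1$.

The two attaching circles of a handle are isotopic as framed circles, up to a reflection
of $D^{n-1}$. So the spin structure of the ball extends over $H$, and $H$ is
parallelizable.

The manifold $\partial H$ is a principal circle bundle over the connected sum of
${\bold C}P^m$ and $(m+1)/2$ copies of $S^1\times S^{2m-1}$. This base has zero Euler
characteristic. By Section 2.2, $\partial H$ is rich. \qed\enddemo

\subheading{8.3. Proof that (c) implies (a)} We first adjust $\chi(W)$. If $n$ is even,
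then $\chi(W)=\chi(M)/2=0$. If $n$ is odd, a connected sum of $W$ with
$S^6\times S^{n-5}$ or with $S^7\times S^{n-6}$ changes $\chi(W)$ by $+2$ or $-2$, and
the inclusion $M\to W$ stays 5-connected. In view of (6-1) and (c), we may therefore
assume that
$$\chi(W)=0,\qquad\text{or else}\qquad \chi(W)=-1\ \text{ and }\ n\equiv3\pmod4.$$

Construct $C$ and $D$ as in Section 6.3. The obstructions to deforming the inclusion
$C\to W$ into $M$, relative to $M$, lie in the groups $H^i(C,M;\pi_i(W,M))$. These
vanish for $i\le5$ by hypothesis, and for $i>5$ by Theorem 7.1. We obtain a retraction
$\rho:C\to M$ homotopic to the inclusion in $W$. Hence $TC=TW|_C$ is stably isomorphic
to $\rho^*TM$.

By Theorem 7.2, the manifold $D$ is rich. If $\chi(W)=-1$, replace $C$ by $C\sqcup H$ and
$D$ by $D\sqcup\partial H$, where $H$ is given by Lemma 8.2, and let $\rho$ map $H$ to a
point. The new $D$ is still rich, since we may interchange the two fields on
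$\partial H$.

In both cases $\chi(C)=0=\chi(M)$, by (6-4). Lemma 8.1 shows that $M$ is obtained from $D$
by a sequence of surgeries satisfying the hypotheses of Theorem 3.3. Therefore $M$ is
rich. In particular, it carries a commuting pair. \qed

\heading{\bf \S 9. Applications}\endheading

In this final section we relate the main theorem to the sign of the torsion, and we list
some classes of manifolds to which it applies.

\subheading{9.1. The Poincar\'e-Reidemeister scalar product} Let $n$ be odd, and let
$\Cal F$ be a flat real vector bundle over $M$. Farber and Turaev define a scalar product
on the line $\det H_*(M;\Cal F)$. By \cite{FT}, Theorem 4.4, it is always positive
definite if $n\equiv3\pmod4$. If $n\equiv1\pmod4$, it is positive definite if and only if
$$\langle w_1(\Cal F)\cup w_{n-1}(M),[M]\rangle\equiv s\chi(M)\cdot\dim\Cal F\pmod2.
\tag9-1$$

\proclaim{9.2. Corollary} Let $M$ be as in Theorem 6.1, with $n$ odd. Then $\R^2$ acts
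locally freely on $M$ if and only if the Poincar\'e-Reidemeister scalar product is
positive definite for every flat real vector bundle over $M$.
\endproclaim

\demo{Proof} The class $w_{n-1}(M)$ is the restriction of a class in
$H^{n-1}(W;\Z/2\Z)\cong H_2(W,M;\Z/2\Z)=0$. So (9-1) holds for all $\Cal F$ exactly when
$s\chi(M)$ is even. Now apply Theorem 6.1. \qed\enddemo

\proclaim{9.3. Corollary} Let $M$ be a closed connected oriented manifold of dimension
$n\ge50$. Conditions (a), (b), (c) of Theorem 6.1 are equivalent in each of the following
cases:

(1) $M$ bounds a manifold built of handles of index at most $n-5$; in particular, $M$ is
the boundary of a Stein domain;

(2) $M$ is the sphere bundle of a vector bundle of rank at least 6 over a closed manifold;

(3) $M$ is 4-connected and bounds as a string manifold.
\endproclaim

\demo{Proof} In case (1), the dual handles have index at least 6, so $M\to W$ is
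5-connected. A Stein domain has handles of index at most $(n+1)/2$. In case (2), take the
disc bundle for $W$. In case (3), surgery makes a string null-bordism 5-connected.
\qed\enddemo

\subheading{9.4. Examples} In the following examples, condition (c) is checked by means of
(6-1).

1. Let $N$ be any closed connected oriented manifold, and let $m\ge5$ and
$n=m+\dim N\ge50$. The manifold $N\times S^m$ has rank at least two if and only if its
Euler characteristic vanishes and, for $n\equiv1\pmod4$, the number $\chi(N)$ is even. In
particular, every finitely presented group is the fundamental group of a manifold covered
by Theorem 6.1 and having rank at least two.

2. The unit tangent bundle of a closed connected manifold $N$ of dimension $d\ge26$ has
rank at least two. Indeed, $2d-1\equiv1\pmod4$ only for odd $d$, and then $\chi(N)=0$.

3. Let $M$ be the link of an isolated hypersurface singularity in ${\bold C}^{m+1}$, where
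$m\ge26$. Take the Milnor fibre for $W$. If $m$ is even, then $M$ has rank at least two. If
$m$ is odd, then $M$ has rank at least two if the Milnor number is odd, and rank one
otherwise.

\subheading{9.5. Questions} The hypothesis of Theorem 6.1 forces the fundamental class of
$M$ to vanish in $H_n(\pi_1(M))$. It was used only to retract $C$ onto $M$. Are conditions
(a) and (b) equivalent for all closed manifolds of large dimension?

The formulas (5-2) and (6-2) have an evident analogue for $k$ fields, in which each collar
is cut into $k$ parts. What is missing is an analogue of Theorem 3.3, where the Euler
characteristic would have to be replaced by the finer obstructions of \cite{AD}. Does a
manifold of span $k$, which bounds with sufficient connectivity and has sufficiently large
dimension, always have rank $k$?

\Refs
\widestnumber\key{RRW}

\ref\key As\by D. Asimov\paper Round handles and non-singular Morse-Smale flows
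\jour Ann. of Math.\vol 102\yr 1975\pages 41-54\endref

\ref\key At\by M.F. Atiyah\book Vector fields on manifolds
\bookinfo Arbeitsgemeinschaft f\"ur Forschung des Landes Nordrhein-Westfalen, Heft 200
\yr 1970\endref

\ref\key AD\by M.F. Atiyah, J.L. Dupont\paper Vector fields with finite singularities
\jour Acta Math.\vol 128\yr 1972\pages 1-40\endref

\ref\key BK\by M. Braverman, T. Kappeler\paper Refined analytic torsion as an element of
the determinant line\jour Geom. Topol.\vol 11\yr 2007\pages 139-213\endref

\ref\key BH\by D. Burghelea, S. Haller\paper Complex-valued Ray-Singer torsion
\jour J. Funct. Anal.\vol 248\yr 2007\pages 27-78\endref

\ref\key CR\by G. Chatelet, H. Rosenberg\paper Manifolds which admit $\R^n$ actions
\jour Publ. Math. IHES\vol 43\yr 1974\pages 245-260\endref

\ref\key CG\by J. Cheeger, M. Gromov\paper Collapsing Riemannian manifolds while keeping
their curvature bounded, I\jour J. Differential Geom.\vol 23\yr 1986\pages 309-346\endref

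\ref\key FT\by M. Farber, V. Turaev\paper Poincar\'e-Reidemeister metric, Euler
structures, and torsion\jour J. reine angew. Math.\vol 520\yr 2000\pages 195-225\endref

\ref\key Kr\by M. Kreck\paper Surgery and duality\jour Ann. of Math.\vol 149\yr 1999
\pages 707-754\endref

\ref\key La\by R.C. Lacher\paper Cell-like mappings, I\jour Pacific J. Math.\vol 30
\yr 1969\pages 717-731\endref

\ref\key Li\by E. Lima\paper Commuting vector fields on $S^3$\jour Ann. of Math.\vol 81
\yr 1965\pages 70-81\endref

\ref\key LMP\by G. Lusztig, J. Milnor, F. Peterson\paper Semi-characteristics and
cobordism\jour Topology\vol 8\yr 1969\pages 357-359\endref

\ref\key RRW\by H. Rosenberg, R. Roussarie, D. Weil\paper A classification of closed
orientable 3-manifolds of rank two\jour Ann. of Math.\vol 91\yr 1970\pages 449-464\endref

\ref\key Sa\by R. Sacksteder\paper Foliations and pseudogroups\jour Amer. J. Math.\vol 87
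\yr 1965\pages 79-102\endref

\ref\key Si\by L.C. Siebenmann\paper Deformation of homeomorphisms on stratified sets
\jour Comment. Math. Helv.\vol 47\yr 1972\pages 123-163\endref

\ref\key SZ\by G. Su, W. Zhang\paper A Cheeger-M\"uller theorem for symmetric bilinear
torsions\jour Chin. Ann. Math. Ser. B\vol 29\yr 2008\pages 385-424\endref

\ref\key Tho\by E. Thomas\paper Vector fields on manifolds\jour Bull. Amer. Math. Soc.
\vol 75\yr 1969\pages 643-683\endref

\ref\key Th\by W. Thurston\paper The theory of foliations of codimension greater than one
\jour Comment. Math. Helv.\vol 49\yr 1974\pages 214-231\endref

\ref\key Tu\by V.G. Turaev\paper Euler structures, nonsingular vector fields, and torsions
of Reidemeister type\jour Math. USSR Izvestia\vol 34\yr 1990\pages 627-662\endref

\ref\key Wa\by C.T.C. Wall\book Surgery on compact manifolds\publ Academic Press
\yr 1970\endref

\endRefs
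\enddocument
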